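\documentclass[12pt]{article}
\usepackage{setspace}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\hgt}{ht}
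\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Const}{Const}

\title{\textbf{Dynamical Mordell--Lang conjecture for general endomorphisms of large degree over function fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{spacing}{1.25}

\maketitle

\begin{abstract}
We prove that in positive characteristic a general endomorphism of $\PP^N$ of large degree has the dynamical Mordell--Lang (DML) property, for all points and all subvarieties. In fact every infinite subset of an orbit is Zariski dense. Here ``general'' refers to a dense Zariski open set, either of the endomorphisms defined over $\overline{\mathbb{F}}_p$, or of those whose coefficients are polynomials of a given positive degree in one variable. In the second case the theorem also holds in characteristic zero. It follows that $100\%$ of the endomorphisms of a given large degree over $\mathbb{F}_p(t)$ have the DML property.
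\end{abstract}

\section{Introduction}

Throughout, varieties are integral, while closed subvarieties may be reducible. We write $\mathbb{N}=\{0,1,2,\dots\}$, and a single integer counts as an arithmetic progression. The orbit of a point $x$ under a self-map $f$ is $\mathcal{O}_f(x)=\{f^n(x)\mid n\in\mathbb{N}\}$.

An endomorphism $f$ of a quasi-projective variety $X$ over a field $K$ has the \emph{DML property} if $\{n\in\mathbb{N}\mid f^n(x)\in V(K)\}$ is a finite union of arithmetic progressions for all $x\in X(K)$ and all closed subvarieties $V\subseteq X$. The following conjecture was posed in \cite{GT09}.

\begin{conjecture}[Ghioca--Tucker]
In characteristic $0$, all endomorphisms of quasi-projective varieties have the DML property.
\end{conjecture}

We refer to \cite{BGT16,Xie} for surveys. The conjecture is known for \'etale maps \cite{BGT10} and for endomorphisms of $\mathbb{A}^2$ \cite{Xie17,Xie}. Recent work deals with split maps \cite{XYZ,Zha} and with curves under certain regular endomorphisms of $\mathbb{A}^N$ \cite{YZ}. The result closest to ours is due to Fakhruddin \cite{Fak14}. He proved that for a \emph{generic} endomorphism of $\PP^N$ in characteristic $0$, every infinite subset of an orbit is Zariski dense. Over $\mathbb{C}$, genericity means that countably many proper subvarieties are removed from the parameter space.

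In characteristic $p$ the DML property can fail for endomorphisms of tori \cite[Example 3.4.5.1]{BGT16}, and even for polarized endomorphisms \cite[Example 5.4]{XY}. Xie, and also Ghioca and Scanlon, guessed that it should nevertheless hold for \emph{most} dynamical systems; see \cite[Section 4]{Xie} and \cite{Yang}. Away from algebraic groups, for which see \cite{CGSZ21}, the evidence known to us is the following.
\begin{enumerate}
\item Birational endomorphisms of $\mathbb{A}^2$ and automorphisms of projective surfaces have the DML property if their first dynamical degree exceeds $1$ \cite{Xie14,Xie23}.
\item Height arguments apply to some systems that are far from polarized, such as products of self-maps of curves with distinct degrees \cite{XY}.
\item Totally inseparable liftings of Frobenius on $\PP^N$ have the DML property. This is the theorem of Yang \cite{Yang}, and it is our starting point.
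\end{enumerate}

All of these systems are special. We confirm the guess for endomorphisms of $\PP^N$ of large degree. Fix $N\geq2$ and $d\geq 2$. For $h\in\mathbb{N}$, let $\cE_h$ be the variety of tuples $\bF=(F^{(0)},\dots,F^{(h)})$, where each $F^{(i)}$ is an $(N+1)$-tuple of forms of degree $d$ in $z_0,\dots,z_N$, and the entries of $F^{(0)}$ have no common zero in $\PP^N$.

\begin{theorem}\label{main}
There is an integer $d_0=d_0(N)$ such that for all $d\geq d_0$ and $h\in\mathbb{N}$, and over every prime field, there is a dense Zariski open subset $U_h\subseteq\cE_h$ with the following property.

Let $k_0$ be an algebraically closed field, with $k_0=\overline{\mathbb{F}}_p$ if $h=0$. Let $\bF\in U_h(k_0)$, let $K$ be any field containing $k_0(t)$, and put
$$f=[F^{(0)}+tF^{(1)}+\cdots+t^hF^{(h)}]:\PP^N_K\rightarrow\PP^N_K.$$
Then for every $x\in\PP^N(K)$, every infinite subset of $\mathcal{O}_f(x)$ is Zariski dense. In particular, $f$ has the DML property.
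\end{theorem}

One open set serves for all points, and for all subvarieties of all dimensions and degrees. Taking $k_0=\overline{\mathbb{Q}}$ and $K=\mathbb{C}$, we also obtain new cases of the Ghioca--Tucker conjecture in every dimension.

Theorem \ref{main} comes from a stronger statement about rational points, in which no orbit appears. Let $K$ be the function field of a curve over an algebraically closed field $k_0$. Let $t$ be a separating variable, with Hasse derivatives $D_i$. We put $\Const(K)=K^p$ in characteristic $p$ and $\Const(K)=k_0$ in characteristic $0$. A tuple $F$ of $N+1$ forms of degree $d$ over $K$ is \emph{admissible of order $h$} if
$$(F,D_1F,\dots,D_hF)\in U_h(K)\qquad\text{and}\qquad D_iF=0\ \text{ for }h<i\leq N.$$
For $h=0$ we also require the coefficients of $F$ to lie in $k_0$. For $h=N$, admissibility is just an open condition on the $N$-jet of $F$.

\begin{theorem}\label{height}
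Let $d\geq d_0$, let $F$ be admissible, and put $f=[F]$. Let $K'/K$ be a finite extension and let $V\subsetneq\PP^N_{K'}$ be a closed subvariety. Then there are $j\in\mathbb{N}$ and $C>0$ such that every point
$$x\in V(K')\cap f^j(\PP^N(K'))$$
has height at most $C$, unless $F$ and $x$ are both defined over $\Const(K')$.
\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{main} holds for every admissible $F$ of positive order (Theorem \ref{general}). This gives the density statement of the abstract (Corollary \ref{density}). We do not compute $d_0$, and we do not treat small degrees. The proof differentiates points, so it does not give the DML property for orbits defined over number fields.
\end{remark}

We outline the proof of Theorem \ref{height}. If it fails, a limit of counterexamples gives an infinite backward orbit of jets. Since $V\neq\PP^N$, for some $m<N$ the $m$-jets at each level fill a variety $W$ of dimension at most $Nm$. The height of the derivatives of a point is at most a fixed multiple of the height of the point. We contradict this by showing that, on the pull-back of $W$ along an inverse branch of $f$, the derivatives define a map of very large volume.

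If the Taylor coefficients of $f$ along the branch were general linear forms in the image point, this would follow from B\'ezout's theorem. The difficulty is that $V$ is chosen after $f$, so $W$ may be adapted to the branch. The main point of the paper is that \emph{no variety can be adapted to many branches at once}. We express this by a condition of Seshadri type on $f$ alone, which we call being \emph{spread}. It holds on a dense open set, and it forces the average volume over many branches to be nearly the expected one (Proposition \ref{average}). Galois conjugate branches have equal volumes, and some step of the backward orbit has many conjugates. So the average controls the branch that we need.

Several ideas are borrowed. Jets were applied to the Mordell--Lang problem by Buium \cite{Bui92} and R\"ossler \cite{Ros13}, to its dynamical version by Yang \cite{Yang}, and to families of hypersurfaces of large degree by Mourougane \cite{Mou12}. Checking an ampleness condition on a deformation of a Fermat-type example is the method of Brotbek \cite{Bro17} and Brotbek--Darondeau \cite{BD18} in hyperbolicity. Siu's inequality is used to compare heights as in \cite{DGH21}, and backward chains of curves appear in \cite{Xie17}.

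~

Section 2 collects facts on heights, jets and volumes. In Section 3 we define spread endomorphisms, show that they exist, and prove the averaging inequality. Theorem \ref{height} is proved in Section 4. Section 5 contains the proof of Theorem \ref{main}, a corollary and some examples.

\section{Preparations}

\subsection{Heights and Hasse derivatives}

A \emph{function field} is the function field $E$ of a smooth projective curve over an algebraically closed field. The height $\hgt(x)$ of $x\in\PP^n(E)$ is the degree of $x^*\mathcal{O}(1)$ on that curve. It extends to $\PP^n(\overline{E})$ by dividing by the degree of a field of definition.

Let $K/k_0$ be a function field with a separating variable $t$. The \emph{Taylor expansion} $g\mapsto\sum_iD_i(g)\eps^i$ is the unique $k_0$-homomorphism $K\to K[[\eps]]$ that lifts the identity and sends $t$ to $t+\eps$. For $x=(1:x_1:\cdots:x_N)$ we put
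$$J^m(x)=(D_ix_b)_{1\leq i\leq m,\ 1\leq b\leq N}\in K^{Nm}.$$

\begin{lemma}\label{jetheight}
We have $\hgt(1:J^m(x))\leq(m+1)\hgt(x)+O(1)$, where the constant depends only on $K$, $t$ and $m$.
\end{lemma}

\begin{proof}
Let $v$ be a place of $K$. The Hasse derivatives with respect to a uniformizer preserve $\mathcal{O}_v$, and each $D_i$ is a $K$-linear combination of finitely many of them. So there is $c_v\geq0$ such that $v(D_ig)\geq-c_v$ for $g\in\mathcal{O}_v$ and $i\leq m$. We may take $c_v=0$ wherever $t$ is regular and \'etale.

Write $x_b=g_b/g_0$, where $g_0,\dots,g_N\in\mathcal{O}_v$ and one of them is a unit. Then $g_0^{i+1}D_ix_b$ is a form of degree $i+1$ in the elements $D_lg_0,D_lg_b$ with $l\leq i$. Hence $-v(D_ix_b)\leq(m+1)(v(g_0)+c_v)$. The numbers $v(g_0)$ add up to $\hgt(x)$.
\end{proof}

\subsection{Pulling back jets}

Until the end of Subsection 4.2, $k$ is an algebraically closed field, $\bF\in\cE_h(k)$ and $f=[F^{(0)}]$. In the application, $k$ will be the algebraic closure of a function field. Let $R$ be the zero locus of $\det(\mathrm{d}f)$. If $f$ is separable, $R$ is a divisor of degree $(N+1)(d-1)$. Put $R'=R\cup\{z_0=0\}$.

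For $u=(u_1,\dots,u_N)$ write $z+z_0u=(z_0,z_1+z_0u_1,\dots,z_N+z_0u_N)$, and expand
\begin{equation}\label{taylor}
\sum_{i=0}^h\eps^iF^{(i)}(z+z_0u)\equiv F^{(0)}(z)+\sum_{(i,I)}M_{i,I}(z)\,\eps^iu^I\pmod{(\eps,u)^{N+1}}.
\end{equation}
The last sum runs over the pairs with $i\leq h$ and $1\leq i+|I|\leq N$. Each $M_{i,I}(z)$ is an $(N+1)$-tuple of forms of degree $d$. We collect all their entries in a vector $M(z)$, and call its length $\rho$. Then $\rho\geq2$, and $\rho$ is bounded in terms of $N$. If $1_l$ denotes the $l$th unit multi-index, then $M_{0,1_l}(z)=z_0\,\partial F^{(0)}/\partial z_l$.

Now let $1\leq m\leq N$ and $q\geq1$. Treat $y\in\mathbb{A}^N$, $J=(J_1,\dots,J_m)\in\mathbb{A}^{Nm}$ and $M=(M_{i,I})\in\mathbb{A}^\rho$ as independent variables. Consider the equation
\begin{equation}\label{inverse}
\Big[(1,y)+\sum_{(i,I)}M_{i,I}\,\eps^{qi}u(\eps)^I\Big]=\Big[1:y+\sum_{i=1}^mJ_i\eps^i\Big]\pmod{\eps^{m+1}}
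\end{equation}
for an unknown jet $u(\eps)=\sum_{i=1}^mu^{(i)}\eps^i$, which we view as a point $u\in\mathbb{A}^{Nm}$. Write $M_{i,I}=(M^0_{i,I},M'_{i,I})$, where $M^0_{i,I}$ is the zeroth entry. Let $T$ be the $N\times N$ matrix with columns $M'_{0,1_l}-M^0_{0,1_l}\,y$.

\begin{lemma}\label{formula}
If $\det T\neq0$, then \eqref{inverse} has a unique solution. It is given by $(1:u)=\varphi(y,J,M)$, where $\varphi$ is a tuple of polynomials whose first entry is a power of $\det T$. Their degrees are at most a constant $\kappa=\kappa(N)$.
\end{lemma}

\begin{proof}
After clearing the denominator, the coefficient of $\eps^i$ expresses $Tu^{(i)}$ as a universal polynomial in $y,J,M,u^{(1)},\dots,u^{(i-1)}$. For fixed $N$, only finitely many such systems occur as $h,m,q$ vary.
\end{proof}

We enlarge $\kappa$ so that $\kappa\geq N(N+2)$.

\begin{remark}\label{meaning}
Suppose that $[\sum_i\eps^{qi}F^{(i)}]$ sends the jet $(1:\zeta+u(\eps))$ to $(1:y+\sum J_i\eps^i)$. Then \eqref{inverse} holds with $M=M(1,\zeta)/F^{(0)}_0(1,\zeta)$, and $T$ is the Jacobian matrix of $f$ at $\zeta$.
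\end{remark}

\subsection{Volumes}

Let $W$ be a variety of dimension $s$ and let $\varphi:W\dashrightarrow\PP^r$ be a rational map. We put $\vol(\varphi)=(\varphi^*\mathcal{O}(1))^s$, computed on a projective model of $W$ on which $\varphi$ is a morphism. Passing to a generically finite cover multiplies the volume by the degree of the cover. We write line bundles additively, and we use the following standard facts, which hold in every characteristic.
\begin{enumerate}
\item A product of nef classes has nonnegative degree on an effective cycle. So such a product does not decrease when a factor $P$ is replaced by a nef class $\Theta$ with $\Theta-P$ effective or nef.
\item If $\varphi$ is a morphism and $\Lambda\subseteq\PP^r$ is a linear subspace of codimension $s$, then $\varphi^{-1}(\Lambda)$ has at most $\vol(\varphi)$ isolated points \cite[Section 12.2]{Ful98}.
\item (Siu's inequality) If $P$ and $H$ are nef on a projective variety of dimension $s$ and $P^s>sP^{s-1}H$, then $P-H$ is big \cite[Theorem 2.2.15]{Laz04}.
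\item For a line bundle on a proper family over a noetherian base, the set of points over which it is ample is open, and it is relatively ample over that set \cite[4.7.1]{EGA}.
\end{enumerate}

\section{Spread endomorphisms}

\subsection{Definition of spread endomorphisms}

Let $\GG\to\PP^N$ be the bundle of lines in $\mathcal{O}\oplus\mathcal{O}(1)^{\oplus\rho}$, with points $(y,[\tau:M])$. The map $(y,[\tau:M])\mapsto(y,[\tau y:M])$ embeds it in $\PP^N\times\PP^{N+\rho}$. Let $H$ and $L$ be the pull-backs of $\mathcal{O}(1)$ from the two factors. Then $M$ is a $\rho$-tuple of sections of $L$, and $\tau$ is a section of $L-H$. Each $\zeta\in\PP^N$ determines the point
$$\sigma(\zeta)=(F^{(0)}(\zeta),[1:M(\zeta)])\in\GG$$
over $f(\zeta)$. We want to say that no curve in $\GG$ is close to $\sigma(\zeta)$ for many inverse branches $\zeta$ of $f$.

Let $\cY_e\subseteq\cE_h\times(\PP^N)^e$ be the closure of the set of $(\bF,\zeta_1,\dots,\zeta_e)$ such that the $\zeta_a$ are distinct and have the same image $y$ under $f$. We scale the $\zeta_a$ so that $F^{(0)}(\zeta_a)=y$. Let
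$$\cB_e\subseteq(\cY_e\times_{\PP^N}\GG)\times(\PP^{\rho-1})^e$$
be defined by the equations $w_a\wedge(M-\tau M(\zeta_a))=0$, where $w_a$ is the point of the $a$th factor $\PP^{\rho-1}$. Let $L_a$ be the pull-back of $\mathcal{O}(1)$ from that factor. For $\lambda\geq1$ put
$$\cN_\lambda=\lambda L+H-\sum_{a=1}^e(L-L_a).$$

\begin{definition}
The tuple $\bF$ is \emph{$(e,\lambda)$-spread} if for every $e'\leq e$ the class $\cN_\lambda$ is nef on the fiber $\cB_{e'}(\bF)$ of $\cB_{e'}\to\cE_h$.
\end{definition}

\begin{lemma}\label{nefample}
If $\cN_\lambda$ is nef on a scheme that is finite over $\GG\times(\PP^{\rho-1})^e$, such as $\cB_e(\bF)$, then $\cN_{\lambda+2}$ is ample on it.
\end{lemma}

\begin{proof}
We have $\cN_{\lambda+2}=(1-\frac1e)\cN_\lambda+\frac1e\big((e+\lambda)L+H+\sum_aL_a\big)$, and the last term is ample.
\end{proof}

\subsection{Existence}

Every $\bF$ is $(e,e)$-spread. We need $\lambda=O(e^{1/\rho})$. We first treat a linear model, in which $M(\zeta_a)$ is replaced by $Q_ay$ for a $\rho\times(N+1)$ matrix $Q_a$.

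\begin{lemma}\label{linear}
There is $C_1=C_1(N)$ with the following property. For every $e$ there are a constant $C(e)$ and an open subscheme $\cU_e$ of the affine space over $\mathbb{Z}$ of tuples $Q=(Q_1,\dots,Q_e)$, meeting every fiber over $\operatorname{Spec}\mathbb{Z}$, such that
$$\sum_{a=1}^e\big(\hgt(y:M)-\hgt(w_a)\big)\leq C_1e^{1/\rho}\hgt(y:M)+C(e)\hgt(1:Q)$$
whenever $E$ is a function field, $Q\in\cU_e(E)$, $y\in E^{N+1}\setminus\{0\}$, $M\in E^\rho$, and the points $w_a\in\PP^{\rho-1}(E)$ satisfy $w_a\wedge(M-Q_ay)=0$.
\end{lemma}

\begin{proof}
Let $\cB(Q)\subseteq\GG\times(\PP^{\rho-1})^e$ be defined by $w_a\wedge(M-\tau Q_ay)=0$. Put $g=\lceil e^{1/\rho}\rceil$ and $\lambda=(N+1)^\rho(1+\rho g)$. Over any algebraically closed field, we construct one $Q$ such that $\cN_\lambda$ is nef on $\cB(Q)$.

Take distinct constants $\alpha_1,\dots,\alpha_g$ and put $\ell_j(y)=\sum_{b=0}^N\alpha_j^{b+1}y_b$. For $y\neq0$, at most $N+1$ of the numbers $\ell_j(y)$ can be equal. Let $Q_1y,\dots,Q_ey$ be the vectors $(\ell_{j_1}(y),\dots,\ell_{j_\rho}(y))$ for $e$ different choices of $(j_1,\dots,j_\rho)$. The vector $M-\tau Q_ay$ can vanish only where $\tau\neq0$. So at most $(N+1)^\rho$ of these vectors vanish at any point of $\GG$.

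Let $\Gamma$ be a smooth projective curve mapping to $\cB(Q)$. At most $(N+1)^\rho$ of the vectors vanish identically on $\Gamma$, and for those we use $(L-L_a)\cdot\Gamma\leq L\cdot\Gamma$. For every other $a$, the number $(L-L_a)\cdot\Gamma$ is the degree of the divisor of common zeros of $M-\tau Q_ay$. Let $\Delta$ be the sum of the divisors of those sections $M_i-\tau\ell_j(y)$ that are not identically zero on $\Gamma$. Then $\deg\Delta\leq\rho g\,L\cdot\Gamma$. Each divisor of common zeros is at most $\Delta$, and each point of $\Gamma$ lies in at most $(N+1)^\rho$ of them. Hence $\sum_a(L-L_a)\cdot\Gamma\leq\lambda L\cdot\Gamma$, and $\cN_\lambda$ is nef.

Let $\cU_e$ be the open set of all $Q$ such that $\cN_{\lambda+2}$ is ample on $\cB(Q)$. By Lemma \ref{nefample} it meets every fiber. Cover it by finitely many principal open subsets of the affine space $\mathbb{A}^n_{\mathbb{Z}}$ of all $Q$. Over each of them, a multiple of $\cN_{\lambda+2}$ is generated by finitely many sections. After multiplication by a form on $\PP^n_{\mathbb{Z}}$ that does not vanish on that subset, these sections extend to the closure of the family $\cB(Q)$ over $\PP^n_{\mathbb{Z}}$. So there is $C(e)$ such that $\cN_{\lambda+2}+C(e)\mathcal{O}_{\PP^n}(1)$ has nonnegative degree on every curve whose generic point lies over $\cU_e$. Since $\hgt(y)\leq\hgt(y:M)$, this is the required inequality, with $\lambda+3=O(e^{1/\rho})$ as the first coefficient.
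\end{proof}

\begin{proposition}\label{exist}
There is $C_2=C_2(N)$, and for every $e$ there is $d_1=d_1(N,e)$, such that the following holds for $d\geq d_1$, for every $h$ and over every prime field. A dense open subset of $\cE_h$ consists of $(e,C_2e^{1/\rho})$-spread tuples.
\end{proposition}

\begin{proof}
The maps $\cB_{e'}\to\cE_h$ are projective. By Lemma \ref{nefample} and the openness of ampleness, it is enough to find one $(e,O(e^{1/\rho}))$-spread tuple over $k$. Put $\mu=(N+1)^N$, $d'=\max(\mu,e(N+1))$ and $r=d-d'$, and assume $r>N$. We take
$$\sum_{i=0}^h\eps^iF^{(i)}(z)=\sum_{b=0}^Nz_b^{\,r}A_b(\eps;z).$$
Here $A_b$ is a polynomial of degree at most $h$ in $\eps$, whose coefficients are $(N+1)$-tuples of forms of degree $d'$. Let $\mathcal{A}$ be the vector space of all $A=(A_b)$. The power map occurs as some $F^{(0)}$, so a general $A$ defines a point of $\cE_h$.

\emph{Step 1: for general $A$, every local multiplicity of $f$ is at most $\mu$.} (For general complex endomorphisms, a bound of this kind is proved in \cite{YZ}.) Consider the $N$-tuples of polynomials in $u$ of degree at most $\mu$ without constant term. Those which, together with $(u)^{\mu+1}$, generate an ideal of colength greater than $\mu$ form a closed cone. This cone meets the linear space
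$$\{(g(u_1),\dots,g(u_N))\mid g(0)=0,\ \deg g\leq N+1\}$$
only at $0$. So it has codimension at least $N+1$. A germ whose $\mu$-jet is outside the cone has multiplicity at most $\mu$, by Nakayama's lemma. For fixed $z$, the linear map sending $A$ to the $\mu$-jet of $F^{(0)}$ at $z$ is surjective. So the condition that $f$ has multiplicity greater than $\mu$ at $z$ has codimension at least $N+1$. The assertion follows, because $z$ depends on $N$ parameters.

The universal endomorphism over $\cE_h$ is finite and flat. Therefore no point occurs more than $\mu$ times in a tuple belonging to $\cY_{e'}(\bF)$.

\emph{Step 2: comparison with the linear model.} Let $z=(1,z_1,\dots,z_N)$ and put $u_0=0$. Let $v_b(z)\in k^{N+1+\rho}$ be the vector of coefficients, as in \eqref{taylor}, of
$$(1+u_b/z_b)^rA_b(\eps;z+u)\quad\text{if }z_b\neq0,\qquad A_b(\eps;z+u)\quad\text{if }z_b=0.$$
As $r>N$, we have $(F^{(0)}(z),M(z))=\sum_bz_b^{\,r}v_b(z)$. Let $v'(z)$ and $v''(z)$ be the first $N+1$ rows and the last $\rho$ rows of the matrix with columns $v_b(z)$. If $v'(z)$ is invertible, then
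$$M(z)=Q(z)F^{(0)}(z),\qquad\text{where }Q(z)=v''(z)v'(z)^{-1}.$$
Once the set of vanishing coordinates is fixed, the entries of $Q(z)$ are rational functions of $z$ whose degrees are bounded in terms of $N$ and $e$, \emph{independently of $d$}.

Call a tuple of $g$ distinct points \emph{good} if each of them has $z_0\neq0$ and $v'$ invertible, and the tuple of their matrices $Q$ lies in $\cU_g$. We claim that a general $A$ has the following property.
\begin{quote}
$(*)$ Whenever $n=(N+1)g\leq e$ distinct points of one fiber of $f$ are divided into $N+1$ tuples of size $g$, one of these tuples is good.
\end{quote}
Fix the $n$ points and a point $y\in\PP^N$. Since $d'\geq e(N+1)$, the $N$-jets of the $A_b$ at these points can be prescribed independently. So the conditions $F^{(0)}(z)\in ky$ at the $n$ points define a linear subspace of $\mathcal{A}$ of codimension $Nn$. At a point with $z_0\neq0$, the condition reads $v'(z)\cdot(z_b^{\,r})_b\in ky$. It allows $v'(z)$ to be invertible and leaves $v''(z)$ free. Thus, for a tuple inside $\{z_0\neq0\}$, failing to be good is a proper closed condition, and different tuples involve independent coordinates. A tuple that meets $\{z_0=0\}$ depends on at least one parameter fewer instead. Hence the data for which no tuple is good have dimension at most
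$$(N+Nn)+(\dim\mathcal{A}-Nn)-(N+1)<\dim\mathcal{A}.$$
This proves the claim. Property $(*)$ says that a constructible set is empty, so it persists over extensions of $k$.

\emph{Step 3: nefness.} Take $A$ as in Steps 1 and 2. Let $\Gamma$ be a smooth projective curve mapping to $\cB_{e'}(\bF)$, with $e'\leq e$. If $\tau=0$ on $\Gamma$, then $L_a=L$ on $\Gamma$ and there is nothing to prove. Otherwise normalize $\tau=1$ at the generic point. Then $L\cdot\Gamma=\hgt(y:M)$ and $L_a\cdot\Gamma=\hgt(w_a)$. Put $\delta_a=(L-L_a)\cdot\Gamma$, so that $\delta_a\leq L\cdot\Gamma$.

Consider a good tuple of size $g$ among the points $\zeta_a\in\PP^N(k(\Gamma))$. We have $\hgt(\zeta_a)=\hgt(y)/d$. So if $d$ is large in terms of $N$ and $e$, then $C(g)\hgt(1:Q)\leq\hgt(y)\leq L\cdot\Gamma$. By Lemma \ref{linear}, the sum of the $\delta_a$ over this tuple is at most $(C_1+1)g^{1/\rho}L\cdot\Gamma$.

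By Step 1, the indices split into at most $\mu$ sets, in each of which the $\zeta_a$ are distinct. If such a set has $n\geq N+1$ elements, then $(*)$ lets us remove a good tuple of size $\lfloor n/(N+1)\rfloor\geq n/(2N+2)$. We repeat this until at most $N$ indices remain. We obtain
$$\sum_a\delta_a\leq\mu\Big(N+(C_1+1)e^{1/\rho}\sum_{i\geq0}\big(1-\tfrac1{2N+2}\big)^{i/\rho}\Big)L\cdot\Gamma.$$
The coefficient is $O(e^{1/\rho})$, with a constant depending only on $N$.
\end{proof}

We need one more open condition. Put $n_0=4N^2(N+1)$.

\begin{lemma}\label{critical}
Let $d\geq2n_0$ and let $f$ be general. If the points $z,f(z),\dots,f^{n_0-1}(z)$ are distinct, then at most $N$ of them lie in $R'$. In particular, $f$ is separable.
\end{lemma}

\begin{proof}
A sequence of $n_0$ distinct points depends on $Nn_0$ parameters, and the $1$-jets of $F^{(0)}$ at these points are independent. Requiring $f$ to send each point to the next imposes $N(n_0-1)$ conditions on the values. Each point in $R'$ imposes one more condition, either on the derivative there or on the point itself. With $N+1$ such points there are more conditions than parameters.
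\end{proof}

\subsection{Application}

Let $W$ be a projective variety of dimension $s\geq1$. Let $\zeta_1,\dots,\zeta_e:W\to\PP^N$ be distinct morphisms with the same composite $y=f\circ\zeta_a$. Let $\GG_W$ be the pull-back of $\GG$ by $y$. By a \emph{section} we mean a section of $\GG_W\to W$ contained in $\{\tau\neq0\}$, that is, an element of $H^0(W,H)^\rho$. Each $\zeta_a$ gives a section $\sigma_a=\sigma(\zeta_a)$. The next inequality is uniform in $W$.

\begin{proposition}\label{average}
Suppose that $\bF$ is $(e,\lambda)$-spread. Let $\Theta$ be the sum of a multiple of $L$ and a line bundle from $W$, and let $\varphi:\GG_W\dashrightarrow\PP^r$ be given by global sections of $\Theta$. Let $\cL$ be a line bundle on $W$ such that $\Theta$, $\cL-H$ and $\kappa(L+\cL)-\Theta$ are nef. Let $\sigma_0$ be any section. Assume that none of $\sigma_0,\dots,\sigma_e$ lies in the base locus of $\varphi$. Then
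$$\frac1e\sum_{a=1}^e\vol(\varphi\circ\sigma_a)\geq\vol(\varphi\circ\sigma_0)-\frac{\kappa^{s+1}2^{s+\rho}(3\lambda)^{\rho-1}}{e}\,\cL^s.$$
\end{proposition}

\begin{proof}
Let $I_a$ be the ideal of $\sigma_a(W)$. Let $\GG'$ be the normalized blow-up of $\GG_W$ along the product of the base ideal of $\varphi$ and the ideals $I_0,\dots,I_e$. Denote the corresponding effective Cartier divisors by $Z,E_0,\dots,E_e$. Then $P=\Theta-Z$ is the pull-back of $\mathcal{O}(1)$ by $\varphi$. Likewise $L_a=L-E_a$ is the pull-back of $\mathcal{O}(1)$ by the projection $\GG'\to\PP^{\rho-1}$ from $\sigma_a$. As $L_a^\rho=0$, we have
\begin{equation}\label{expand}
P^sL^\rho=\sum_D\ord_D(E_a)\,P^sT_a\cdot D,\qquad T_a=\sum_{i=0}^{\rho-1}L_a^iL^{\rho-1-i},
\end{equation}
where $D$ runs over the components of $E_a$. All terms are nonnegative, and $L=H$ on each such $D$.

Exactly one component of $E_a$ dominates $W$. It has multiplicity one and is generically a $\PP^{\rho-1}$-bundle over $W$, so it contributes $\vol(\varphi\circ\sigma_a)$. Taking $a=0$ gives
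\begin{equation}\label{semicont}
\vol(\varphi\circ\sigma_0)\leq P^sL^\rho.
\end{equation}

\emph{Any other component $D$ with $\ord_D(E_a)>\ord_D(Z)$ contributes zero.} Indeed, near the center of $D$ the coordinates $\varphi_i$ of $\varphi$ are polynomials in $M$ with coefficients in $\mathcal{O}_W$, and $\varphi_i-\sigma_a^*\varphi_i\in I_a$. The least order of the $\varphi_i$ along $D$ is $\ord_D(Z)$. So $\varphi$ and $\varphi\circ\sigma_a$ have the same reduction at the valuation $\ord_D$. This valuation is nontrivial on $k(W)$, so its residue field on $k(W)$ has transcendence degree at most $s-1$. Hence the image of $D$ in $W\times\PP^r\times\PP^{\rho-1}$ has dimension at most $s+\rho-2<\dim D$. The restrictions of $P,L,L_a$ to $D$ come from this product, so $P^sT_a\cdot D=0$.

Let $S(D)$ be the set of $a\in\{1,\dots,e\}$ such that $D\subseteq E_a$. Adding up \eqref{expand}, we get
\begin{equation}\label{defect}
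\sum_{a=1}^e\big(P^sL^\rho-\vol(\varphi\circ\sigma_a)\big)\leq\sum_D\ord_D(Z)\,P^s\Big(\sum_{a\in S(D)}(L+L_a)\Big)^{\rho-1}\cdot D.
\end{equation}

Now we use that $\bF$ is spread. For every nonempty $S\subseteq\{1,\dots,e\}$, the variety $\GG'$ maps to $\cB_{|S|}(\bF)$. So $\lambda L+H-\sum_{a\in S}E_a$ is nef. Moreover $|S(D)|\leq\lambda$. To see this, note that the sections indexed by $S(D)$ have a common point. A line through that point in a fiber of $\GG_W$ gives a curve in $\cB_{|S(D)|}(\bF)$ on which $L$ has degree $1$, while $H$ and all $L_a$ have degree $0$.

Put $\cN=3\lambda L+H-\sum_{a=1}^eE_a$. This class is nef, and so is
$$\cN-\sum_{a\in S(D)}(L+L_a)=(3\lambda-2|S(D)|)L+H-\sum_{a\notin S(D)}E_a.$$
Therefore the right side of \eqref{defect} is at most
$$Z\cdot P^s\cN^{\rho-1}\leq\Theta^{s+1}(3\lambda L+H)^{\rho-1}\leq\kappa^{s+1}(3\lambda)^{\rho-1}(L+\cL)^{s+\rho}.$$
Finally, $L^\rho$ is the class of the section $M=0$, on which $L=H$. Hence $(L+\cL)^{s+\rho}\leq2^{s+\rho}\cL^s$. Together with \eqref{semicont}, this proves the proposition.
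\end{proof}

\textbf{Choice of the constants.} For $\lambda=C_2e^{1/\rho}$, the coefficient of $\cL^s$ is $O(e^{-1/\rho})$. We fix $e=e(N)\geq2$ so large that, for all $s\leq N^2$ and all possible $\rho$,
\begin{equation}\label{error}
\kappa^{s+1}2^{s+\rho}(3C_2e^{1/\rho})^{\rho-1}/e\leq2^{-s-1}.
\end{equation}
Then we fix
$$d_0>\max\{d_1(N,e),\ 2n_0,\ e^2,\ 2N^2(N+1)(2\kappa)^{N^2}\}.$$
For $d\geq d_0$, let $U_h\subseteq\cE_h$ be a dense open set on which the conclusions of Proposition \ref{exist} and Lemma \ref{critical} hold. If $h\geq1$, we also require $F^{(1)}\neq0$ on $U_h$. \emph{From now on $d\geq d_0$ and $\bF\in U_h(k)$.}

\section{The proof of Theorem \ref{height}}

We apply Proposition \ref{average} twice. The first application, to conormal vectors, moves a backward orbit off the critical locus. The second, to jets, gives the height inequality.

\subsection{Backward chains of subvarieties}

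\begin{proposition}\label{chain}
Let $V_0,V_1,\dots$ be irreducible closed subvarieties of $\PP^N_k$ of positive dimension, with $f(V_{j+1})=V_j$. Then a given hypersurface contains $V_j$ for only finitely many $j$.
\end{proposition}

\begin{proof}
By lifting a curve in $V_0$, we may assume that the $V_j$ are curves. Put $E=k(V_0)$, and choose generic points $\eta_j\in V_j(\overline{E})$ with $f(\eta_{j+1})=\eta_j$. Then $\hgt(\eta_j)=d^{-j}\hgt(\eta_0)$. In particular the $\eta_j$ are distinct.

For a nonzero cotangent vector $\omega$ at $\eta\in\PP^N(\overline{E})$, let $-\hgt(\omega)$ be the normalized degree of the line subbundle of $\eta^*\Omega_{\PP^N}$ that it spans. Since $\Omega_{\PP^N}(1)\subseteq\mathcal{O}^{N+1}$, we have $\hgt(\omega)\geq\hgt(\eta)$. Suppose that $\eta\notin R$ and $\omega=f^*\omega'$. Then $\hgt(\omega')-\hgt(\omega)$ is the degree of the divisor along which $f^*$ vanishes on the line spanned by $\omega'$. This divisor is at most $\eta^*R$, so
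\begin{equation}\label{push}
\hgt(\omega')\leq\hgt(\omega)+(N+1)\big(\hgt(f(\eta))-\hgt(\eta)\big).
\end{equation}

\emph{Step 1: there is $j$ such that $[k(\eta_{j+1}):k(\eta_j)]\geq e$ and none of $\eta_{j+1},\dots,\eta_{j+N+1}$ lies in $R'$.} By Lemma \ref{critical}, the second condition fails for at most $n/(4N)+O(1)$ of the indices $j<n$. Each extension has degree at most $d^N$, and $e\leq\sqrt d$. If no such $j$ existed, then $[k(\eta_n):E]\leq d^{3n/4+O(1)}$. But $[k(\eta_n):E]\deg V_0=d^n\deg V_n\geq d^n$.

Fix such a $j$, and rescale all degrees so that $\hgt(\eta_j)=1$.

\emph{Step 2: every nonzero conormal vector $\omega$ to $V_{j+1}$ at $\eta_{j+1}$ has $\hgt(\omega)>\frac12$.} Suppose not. The extension $k(\eta_{j+1})/k(\eta_j)$ is separable, so $(\eta_{j+1},\omega)$ has $e$ conjugates $(\zeta_a,\omega_a)$ over $k(\eta_j)$ with distinct $\zeta_a$. Let $W$ be a smooth projective curve over whose function field they are all defined. Thus $y=\eta_j$ and $\deg H=1$.

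Write $\omega_a=f^*\omega_a'$. The $\omega'_a$ are conormal to $V_j$, and $\hgt(\omega'_a)\leq N+2$ by \eqref{push}. So they span a subbundle $\cS\subseteq y^*\Omega_{\PP^N}$ of rank $c$, with
$$1\leq c\leq N-1,\qquad c\leq\deg\cS^\vee\leq c(N+2).$$
On $\GG_W$, pairing $\cS(H)\subseteq\mathcal{O}^{N+1}$ with the vectors $M_{0,1_l}$ gives $N$ global sections of $\cS^\vee(L-H)$. Their $c\times c$ minors are global sections of $\Theta=cL+\det(\cS^\vee(-H))$. Let $\varphi$ be the map that they define. The nefness hypotheses of Proposition \ref{average} hold with $\cL=H$.

The bundle $\cS^\vee$ is generated by the global vector fields on $\PP^N$. Since $W$ is a curve and $N\geq c+1$, it is generated at every point by $N$ general vector fields. Take the $M_{0,1_l}$ to be the corresponding tuples of linear forms in $y$. This gives a section $\sigma_0$ with $\vol(\varphi\circ\sigma_0)=\deg\cS^\vee$.

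Along $\sigma_a$, the $N$ sections of $\cS^\vee$ are the images under $\mathrm{d}f$ of the vector fields $z_0\,\partial/\partial z_l$ at $\zeta_a$. They generate $\cS^\vee$ generically, because $\zeta_a\notin R'$. But they all vanish on the line spanned by $\omega'_a$ along a divisor of degree $\hgt(\omega_a')-\hgt(\omega_a)\geq\frac12$. All the minors vanish along that divisor. So $\vol(\varphi\circ\sigma_a)\leq\deg\cS^\vee-\frac12$ for every $a$. This contradicts Proposition \ref{average}, in which the error is at most $\frac14$ by \eqref{error}.

\emph{Step 3.} Let $i>j$, and suppose that none of $\eta_{j+1},\dots,\eta_i$ lies in $R$. Let $G$ be a nonzero form of least degree that vanishes on $V_i$. In characteristic $p$ it is not a $p$th power. So in every characteristic some partial derivative of $G$ is nonzero, and by minimality it does not vanish on $V_i$. Thus $\mathrm{d}G$ is a nonzero conormal vector at $\eta_i$, of height at most $d^{j-i}\deg G$. We transport it to $\eta_{j+1}$. By \eqref{push} and Step 2,
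$$\tfrac12<d^{j-i}\deg G+(N+1)/d.$$
As $d\geq4(N+1)$, we get $\deg G>d^{i-j}/4$.

Suppose that there is a first index $i+1>j$ with $\eta_{i+1}\in R$. Then $i\geq j+N+1$ by Step 1, and $V_i\subseteq f(R)$. This is impossible, since $\deg f(R)\leq(N+1)d^N\leq d^{N+1}/4$. So the bound $\deg G>d^{i-j}/4$ holds for every $i>j$, and the proposition follows.
\end{proof}

\begin{corollary}\label{dense}
Every infinite orbit in $\PP^N(k)$ is Zariski dense.
\end{corollary}

\begin{proof}
The closures of the tails of the orbit stabilize to a closed set $Y$ of positive dimension with $f(Y)=Y$. The map $f$ permutes the components of $Y$ of largest dimension, and they form a periodic chain. By Proposition \ref{chain}, $Y=\PP^N$.
\end{proof}

\subsection{Backward orbits of jets}

Let $\Omega$ be a field containing $k$, and let $q\geq1$. A \emph{backward orbit of jets} is a sequence $\gamma_j\in\PP^N(\Omega[[\eps]])$, $j\in\mathbb{N}$, such that
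$$\gamma_j\equiv\Big[\sum_{i=0}^h\eps^{qi}F^{(i)}(\gamma_{j+1})\Big]\pmod{\eps^{N+1}},$$
and such that the points $\xi_j=\gamma_j(0)$ do not lie in $\PP^N(k)$. We apply Proposition \ref{chain} to the loci of the $\xi_j$ over $k$. It shows that $\xi_j\notin R'$ for large $j$. For those $j$ we write $\gamma_j=(1:\xi_j+\sum_{i\geq1}J_{j,i}\eps^i)$ and $J^m_j=(J_{j,1},\dots,J_{j,m})$.

\begin{proposition}\label{big}
Suppose that for all large $j$:
\begin{enumerate}
\item $k(\xi_j,J_j^{N-1})$ has transcendence degree at most $N(N-1)$ over $k$;
\item either $h\geq1$ and $q=1$, or $J_{j,1}\neq0$.
\end{enumerate}
Then there are an index $j$ and an integer $1\leq m\leq N-1$ with the following property. Take a projective model of $k(\xi_{j+1},J^m_{j+1})$ on which $(1:J^m_{j+1})$ and $\xi_{j+1}$ are morphisms, and let $P$ and $H'$ be the pull-backs of $\mathcal{O}(1)$ by them. Then $P-(N+1)H'$ is big.
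\end{proposition}

\begin{proof}
We drop finitely many terms, so that (i) and (ii) always hold and no $\xi_j$ lies in $R'$.

\emph{Step 1: the choice of $m$ and $j$.} Put $K^m_j=k(\xi_j,J^m_j)$. By Lemma \ref{formula} and Remark \ref{meaning}, $K^m_{j+1}=K^m_j(\xi_{j+1})$ is a finite separable extension of $K^m_j$. So the transcendence degree $s_m$ of $K^m_j$ does not depend on $j$. We have $s_0\geq1$ and $s_{N-1}\leq N(N-1)$. Let $m$ be minimal with $s_m\leq Nm$. Then $1\leq m\leq N-1$, and $s=s_m\geq s_{m-1}>N(m-1)$. Hence
$$c=Nm-s\quad\text{satisfies}\quad0\leq c\leq N-1.$$

The algebraic closure $E'$ of $k(\xi_0)$ in $K^m_0$ is finite over $k(\xi_0)$. Since $k(\xi_n)/k(\xi_0)$ is separable,
$$[K^m_n:K^m_0]=[E'(\xi_n):E']\geq[k(\xi_n):k(\xi_0)]\big/[E':k(\xi_0)].$$
By the projection formula, $[k(\xi_n):k(\xi_0)]$ is at least a positive constant times $d^n$. As $d>e$, there is $j$ with $[K^m_{j+1}:K^m_j]\geq e$.

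Let $W_0\subseteq\mathbb{A}^N\times\mathbb{A}^{Nm}$ be the locus of $(y,J)=(\xi_j,J^m_j)$. It has dimension $s$. Let $\zeta_1=\xi_{j+1},\zeta_2,\dots,\zeta_e$ be distinct conjugates over $K_j^m$. Let $W$ be a projective model of the Galois closure of $K^m_{j+1}/K^m_j$ on which the $\zeta_a$, $(1:y:J)$ and $(1:J^m_{j+1})$ are morphisms. Let $A$ be the pull-back of $\mathcal{O}(1)$ by $(1:y:J)$. Then $A-H$ is effective, $H=dH'$, and
$$A^s=[k(W):k(W_0)]\deg W_0.$$

The polynomials of Lemma \ref{formula} give global sections of $\Theta=\kappa(L+A)$, and hence a map $\varphi:\GG_W\dashrightarrow\PP^{Nm}$. No $\sigma_a$ lies in its base locus, since $\zeta_a\notin R'$. By Remark \ref{meaning}, $\varphi\circ\sigma_1=(1:J^m_{j+1})$. The maps $\varphi\circ\sigma_a$ are Galois conjugates of this one. Therefore, on $W$,
\begin{equation}\label{equalvol}
\vol(\varphi\circ\sigma_a)=P^s\qquad(1\leq a\leq e).
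\end{equation}

\emph{Step 2: there is a section $\sigma_0$ with $\vol(\varphi\circ\sigma_0)\geq A^s$.} By (ii), we can choose $\beta\in k^N$ such that $J_1-\beta$ is not identically zero on $W_0$, and such that $\beta=0$ unless $h\geq1$ and $q=1$. Define $\sigma_0$ by $M^0_{i,I}=0$ and
$$\sum_{(i,I)}M'_{i,I}\,\eps^iu^I=\eps\beta+\sum_{i=1}^m\theta_i(y)u_1^i+\sum_{l=2}^Nu_lB_l(u_1).$$
Here the $\theta_i:\mathbb{A}^N\to\mathbb{A}^N$ are general affine maps, and the $B_l$ are general polynomials of degree at most $m-1$ with coefficients in $k^N$. All entries of $M$ are affine functions of $y$, so $\sigma_0$ is a section. Along it, $T=(\theta_1(y),B_2(0),\dots,B_N(0))$. So $\sigma_0$ is not in the base locus, and $\varphi\circ\sigma_0$ is a morphism on $W_0\cap\{\det T\neq0\}$.

Let $\Lambda\subseteq\mathbb{A}^{Nm}$ be the affine subspace of all jets
$$u(\eps)=\eps\,(1,\alpha_2,\dots,\alpha_{c+1},0,\dots,0).$$
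This makes sense because $c\leq N-1$, and $\Lambda$ has codimension $s$. For $u\in\Lambda$, equation \eqref{inverse} becomes
$$\sum_{i=1}^mJ_i\eps^i=\eps\beta+\sum_{i=1}^m\theta_i(y)\eps^i+\sum_{l=2}^{c+1}\alpha_l\,\eps B_l(\eps).$$
Let $\Pi$ be the set of $(y,J)$ that satisfy this for some $\alpha$. It is the graph of a general affine map plus a general vector subspace of dimension $c$. Thus $\Pi$ is a general affine subspace of codimension $s$, and it meets $W_0$ in $\deg W_0$ distinct points.

On $\Pi$ we have $\det T=\det(J_1-\beta,B_2(0),\dots,B_N(0))$. For general $B_l$, the right side vanishes on a proper closed subset of $W_0$ that does not depend on the $\theta_i$. The constant terms of the $\theta_i$ translate $\Pi$ arbitrarily, so a general $\Pi$ avoids this subset. Hence the preimage of $\Lambda$ in $W_0\cap\{\det T\neq0\}$ consists of $\deg W_0$ isolated points. So $\varphi\circ\sigma_0$ has volume at least $\deg W_0$ on $W_0$, and at least $A^s$ on $W$.

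\emph{Step 3.} We apply Proposition \ref{average} with $\cL=A+H$. We have $\cL^s\leq2^sA^s$. By \eqref{error}, \eqref{equalvol} and Step 2,
$$P^s\geq\tfrac12A^s.$$
On the other hand, $\varphi\circ\sigma_1$ is given by sections of $\kappa(H+A)$. So $2\kappa A-P$ is effective, and
$$s(N+1)P^{s-1}H'\leq\frac{s(N+1)(2\kappa)^{s-1}}{d}A^s<\tfrac12A^s$$
by the choice of $d_0$. The inequality $P^s>s(N+1)P^{s-1}H'$ descends to the model of $K^m_{j+1}$. Siu's inequality completes the proof.
\end{proof}

\subsection{End of the proof}\label{endproof}

Let $F$ be admissible of order $h$ over $K$. Put $k=\overline{K}$ and $\bF=(F,D_1F,\dots,D_hF)\in U_h(k)$. Let $q$ be the inseparable degree of $K'/K$. If $q>1$, then $K'^q$ is the separable closure of $K$ in $K'$, because these are function fields of one variable over a perfect field. So $t'=t^{1/q}$ is a separating variable of $K'$, and we take Taylor expansions on $K'$ with respect to $t'$. Modulo $\eps^{N+1}$, the expansion of $F$ is $\sum_{i\leq h}\eps^{qi}F^{(i)}$. Moreover, $F$ is defined over $\Const(K')$ unless $h\geq1$ and $q=1$.

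\begin{proof}[Proof of Theorem \ref{height}]
Suppose that the theorem fails. Then for every $n$ there are points $x_{n,0},\dots,x_{n,n}\in\PP^N(K')$ such that
$$f(x_{n,j+1})=x_{n,j},\qquad x_{n,0}\in V,\qquad\hgt(x_{n,0})\geq n,$$
and such that $F$ and $x_{n,0}$ are not both defined over $\Const(K')$.

Fix a nonprincipal ultrafilter on $\mathbb{N}$. Let $K^*\subseteq\Omega$ be the ultrapowers of $K'\subseteq k$. The sequence $(x_{n,j})_n$ defines a point $\xi_j\in\PP^N(K^*)$. Its heights tend to infinity, so $\xi_j\notin\PP^N(k)$. Termwise Taylor expansion is a homomorphism $K^*\to K^*[[\eps]]$, and it sends the $\xi_j$ to a backward orbit of jets.

We check the hypotheses of Proposition \ref{big}. The extension $K^*/K'$ is elementary, hence separable, and $\xi_j\in f^{-j}(V)$. So $K'(\xi_j)/K'$ has a separating transcendence basis with at most $N-1$ elements. By Hensel's lemma, $K'(\xi_j,J^m_j)$ is generated over $K'(\xi_j)$ by the first $m$ derivatives of these elements. Its transcendence degree is therefore at most $(N-1)(m+1)$, which gives (i). If $h=0$ or $q>1$, then $F$ is defined over $\Const(K')$. In that case $x_{n,0}$ is not, and hence no $x_{n,j}$ is. This gives (ii).

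Take $j$, $m$ and the model given by Proposition \ref{big}. A positive multiple of $P-(N+1)H'$ is an effective divisor. The $\Omega$-point $(\xi_{j+1},J^m_{j+1})$ is generic on the model. So it is represented by a sequence of $k$-points that avoid this divisor for almost all $n$, in the sense of the ultrafilter. The height attached to an effective divisor is bounded below outside the divisor. Hence, for almost all $n$,
$$\hgt(1:J^m(x_{n,j+1}))\geq(N+1)\hgt(x_{n,j+1})-O(1).$$
By Lemma \ref{jetheight}, the left side is at most $N\hgt(x_{n,j+1})+O(1)$. So $\hgt(x_{n,j+1})$ is bounded for almost all $n$, a contradiction.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{The proof and a generalization}

We write $x_n=f^n(x)$. The Northcott property fails over an infinite constant field, so we first exclude infinite orbits of bounded height.

\begin{lemma}\label{northcott}
Let $F$ be admissible, let $K'/K$ be finite, and let $x\in\PP^N(K')$ have an infinite orbit. Suppose that for no $n$ are $F$ and $x_n$ both defined over $\Const(K')$. Then $\hgt(x_n)\to\infty$.
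\end{lemma}

\begin{proof}
Suppose not. Since $\hgt\circ f=d\cdot\hgt+O(1)$, the heights of the $x_n$ are bounded. Write $K'=k_0(B)$ with $B$ smooth and projective. The $x_n$ are then $k_0$-points of a scheme of finite type that parametrizes morphisms $B\to\PP^N$. Let $k_0^*$ be the ultrapower of $k_0$. The sequence $(x_{n-j})_n$ defines a point $\xi_j\in\PP^N(k_0^*(B))$, and $f(\xi_{j+1})=\xi_j$. The morphism $\xi_0$ is not defined over $k_0$, because the $x_n$ are distinct.

Choose algebraically closed fields $k_0\subseteq k_1\subset k_2\subseteq k_0^*$ such that $k_2/k_1$ has transcendence degree one, and $\xi_0$ is defined over $k_2$ but not over $k_1$. Each $k_i(B)$ is algebraically closed in $k_0^*(B)$. So every $\xi_j$ is defined over $k_2(B)$, and none is algebraic over $k_1(B)$. Thus $\xi_j$ is a rational map $\Gamma_j\times B\dashrightarrow\PP^N$ over $k_1$, where $\Gamma_j$ is a smooth projective curve.

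Let $k\subset\Omega$ be the algebraic closures of $k_1(B)\subset k_2(B)$. With $t'$ as in Subsection \ref{endproof}, the Taylor expansions of the $\xi_j$ form a backward orbit of jets. Hypothesis (i) of Proposition \ref{big} holds because $\Omega/k$ has transcendence degree one, and (ii) holds by assumption. So for some $j$ and some $m\leq N-1$, we have $\deg P>(N+1)\deg H'$ on the curve $\Gamma_{j+1}\otimes_{k_1}k$.

However, $\xi_{j+1}$ has only finitely many points of indeterminacy. It is therefore a morphism on $\Gamma_{j+1}\times B^\circ$, for a dense open $B^\circ\subseteq B_{k_1}$ on which $t'$ is regular and \'etale. The Hasse derivatives preserve the local rings of this surface. So the computation in Lemma \ref{jetheight} applies at every point of the generic fiber over $B^\circ$, with $c_v=0$. It gives $\deg P\leq(m+1)\deg H'$, a contradiction.
\end{proof}

\begin{theorem}\label{general}
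Let $d\geq d_0$, and let $F$ be admissible of order $h$ over a function field $K/k_0$. If $h=0$, assume that $k_0=\overline{\mathbb{F}}_p$. Then over every extension of $K$, every infinite subset of an orbit of $f=[F]$ is Zariski dense.
\end{theorem}

\begin{proof}
Suppose that $x$ has an infinite orbit and that a nonzero form $G$ vanishes at infinitely many $x_n$.

We first specialize. Scale $x$ and $G$ so that one coordinate and one coefficient equal $1$. Consider the $\overline{K}$-algebra generated by the coordinates of $x$ and the coefficients of $G$. Each of its $\overline{K}$-points gives a pair $(x',G')$ with $G'\neq0$ and with $G'(f^n(x'))=0$ for infinitely many $n$. If $x\notin\PP^N(\overline{K})$, then the possible $x'$ form a constructible set of positive dimension. That set contains points of arbitrarily large height, whereas preperiodic points have bounded height. So we may assume that $x$ and $G$ are defined over $\overline{K}$. If the orbit is defined over a subfield $K'$, we may further take $G$ over $K'$, by expanding it in a basis of $\overline{K}/K'$.

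\emph{The case $h\geq1$.} The fields $K(x_n)$ are finite over $K$ and decrease. After dropping finitely many terms, they are all equal to one field $K'$. If $K'/K$ is separable, then $F$ is not defined over $\Const(K')$, since $D_1F\neq0$. Otherwise $K\subseteq K'^p$. Then no $x_n$ is defined over $K'^p$, since $x_n$ generates $K'$ over $K$. By Lemma \ref{northcott}, $\hgt(x_n)\to\infty$. As $x_n\in f^j(\PP^N(K'))$ for $n\geq j$, this contradicts Theorem \ref{height} for $V=\{G=0\}$.

\emph{The case $h=0$.} Constant points are preperiodic, so no $x_n$ is constant. Let $x$ be defined over a function field $K'$. Let $a_n$ be maximal such that $x_n$ is defined over $K_n=K'^{p^{a_n}}$. Then $a_{n+1}\geq a_n$, and equality holds if $x_n\notin R$, by the chain rule. The curve of $K'$ is defined over a finite field, so the $K_n$ fall into finitely many isomorphism classes over $k_0$. Choose $j$ and $C$ as in Theorem \ref{height} for $V=R$ and for all these fields. Enlarge $j$ so that $d^j>C$.

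Suppose that $x_n\in R$ while $x_{n-j},\dots,x_{n-1}\notin R$. Then $K_{n-j}=K_n$. So $x_n$ lies in $f^j(\PP^N(K_n))$, has height at least $d^j$ over $K_n$, and is not defined over $K_n^p$. This is impossible. Hence, if the orbit visited $R$ infinitely often, a tail of it would lie in $\bigcup_{i\leq j}f^{-i}(R)$, contrary to Corollary \ref{dense}. So there are finitely many visits, and $K_n$ is independent of $n$ for large $n$. Over that field the heights of the $x_n$ tend to infinity, and Theorem \ref{height} for $V=\{G=0\}$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $F=\sum_{i\leq h}t^iF^{(i)}$. The tuple $(F,D_1F,\dots,D_hF)$ specializes to $\bF$ at $t=0$, so it lies in $U_h(k_0(t))$. Also $D_iF=0$ for $i>h$. Thus $F$ is admissible, and Theorem \ref{general} applies. An infinite orbit therefore meets each proper closed subvariety in a finite set. For a finite orbit, every return set is eventually periodic. This proves the DML property.
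\end{proof}

\subsection{A corollary and some examples}

\begin{corollary}\label{density}
Let $d\geq d_0$ and let $\mathbb{F}$ be a finite field of characteristic $p$. Choose $N+1$ forms of degree $d$ uniformly at random, with coefficients in $\mathbb{F}[t]$ of degree less than $n$. With probability at least
$$1-C\,|\mathbb{F}|^{-\lfloor n/(N+1)\rfloor},\qquad C=C(N,d,p),$$
they define an endomorphism of $\PP^N$ that has the DML property over every extension of $\mathbb{F}(t)$.
\end{corollary}

\begin{proof}
The complement of $U_N$ in the ambient affine space lies in a hypersurface over $\mathbb{F}_p$, of some degree $C\geq1$. We may assume that $r=\lfloor n/(N+1)\rfloor\geq1$. Let $\alpha$ have degree $r$ over $\mathbb{F}$, with minimal polynomial $\pi$. The map $g\mapsto g(\alpha+\eps)$ identifies $\mathbb{F}[t]/(\pi^{N+1})$ with $\mathbb{F}(\alpha)[\eps]/(\eps^{N+1})$. So the value of $(F,D_1F,\dots,D_NF)$ at $\alpha$ is uniformly distributed over the $\mathbb{F}(\alpha)$-points of the affine space. It lies on the hypersurface with probability at most $C|\mathbb{F}|^{-r}$. Otherwise $F$ is admissible of order $N$, and Theorem \ref{general} applies.
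\end{proof}

\begin{example}
Let $d\geq d_0$ be a power of $p$, and let $G_1,\dots,G_{N+1}$ be general $(N+1)$-tuples of forms of degree $d$ over $\overline{\mathbb{F}}_p$. Then
$$F=(z_0^d,\dots,z_N^d)+tG_1+\cdots+t^{N+1}G_{N+1}$$
has a general $N$-jet at $t=1$, so it is admissible of order $N$. Hence $[F]$ has the DML property over every extension of $\overline{\mathbb{F}}_p((t))$. It is a lifting of Frobenius, but it is separable, unlike the maps in \cite{Yang}.
\end{example}

\begin{example}
Let $d\geq d_0$ and $h=1$, and take all coefficients of $F^{(0)}$ and $F^{(1)}$ algebraically independent over the prime field. Then the coefficients of $F^{(0)}+tF^{(1)}$ are algebraically independent as well. So for $d\geq d_0$, Theorem \ref{main} contains Fakhruddin's theorem on the orbits of the generic endomorphism, and extends it to every characteristic.
\end{example}

\end{spacing}
\end{document}
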